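# Distance Queries from Summarized Data: Optimal for Every Sum Aggregate

Claude

*Autonomous unpublished manuscript*

## Abstract

Data that is recorded repeatedly is often kept only as small summaries, one for each snapshot. A distance query names a few snapshots and a set of keys, and asks how much the values of these keys differ. Weighted samples and linear sketches answer some of these queries, but their optimality is known only for particular families of distances.

We determine the smallest summary for *every* sum aggregate of a fixed number of snapshots, up to polylogarithmic factors in size and a constant factor in error. The answer is the value $\Lambda$ of a family of semidefinite programs over the values of a single key. Any summary needs $\Omega(\Lambda)$ bits, and one construction always achieves $\tilde O(\Lambda+1)$ bits.

When error is measured against the mass of the data, we show that a coordinated weighted sample is an optimal summary, whatever the function. We also obtain the tight tradeoff between sampling and sketching for $L_p$ distances, and characterize the coordinate-wise distances that have small sketches.

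## 1 Introduction

Traffic counts, word frequencies and sensor readings are measured again and again over the same *keys*. Each round of measurement is an *instance*. Instances are summarized separately, often long before anyone asks how they differ. A query then selects $r$ instances and a set $H$ of keys, and asks for
$$F(H)=\sum_{h\in H} f(\boldsymbol v(h)),$$
where $\boldsymbol v(h)$ lists the $r$ values of key $h$. The exponentiated range $\mathrm{RG}_p(\boldsymbol v)=(\max\boldsymbol v-\min\boldsymbol v)^p$ gives the $L_p^p$ distance. Other choices of $f$ give one-sided distances, divergences, intersections and inner products.

Cohen [11] derived estimators for $L_p^p$ from weighted samples, and compared samples with linear sketches. A sample lets us choose $H$ after the fact, but its error scales with the magnitude of the data. The error of a standard linear sketch scales with the distance, but the sketch is built for one metric and for the full vectors. Two basic questions remain. For a given $f$ and a given accuracy, how small can a summary be? And when is a sample the right summary?

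To treat both kinds of accuracy together, we let each key contribute a *tolerance* $c(\boldsymbol v(h))$. The permitted error is the total tolerance of all keys.

| tolerance $c(\boldsymbol v)$ | permitted error |
|---|---|
| $\varepsilon f(\boldsymbol v)$ | a fraction of the total distance, as with sketches |
| $\max_i\mu(v_i)$, for a weight function $\mu$ | proportional to the total weight, as with samples |
| a sum of the two | the range in between |

The total must run over all keys, since a summary with small relative error on every $H$ would reveal each key separately.

**Contributions:**

We determine the optimal summary size for all $f$ and all tolerances that meet two mild conditions (Theorem 2.1 and Section 6). The function needs no monotonicity, smoothness, symmetry or translation invariance, and the values can come from any finite set. The bounds are tight in the dependence on accuracy as well as on the number of keys. The lower bound holds for arbitrary summaries and estimators. The upper bound applies a *sum estimator*, which estimates each key separately and adds the results, to sketches of nested samples.

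When the tolerance is a weight, the sketches are unnecessary. A shared-seed sample with Probability Proportional to Size (PPS) that holds $O((\Lambda+1)\log n)$ of the $n$ keys suffices, whereas any summary needs $\Omega(\Lambda)$ bits (Theorem 4.2). The coordinated sampling used in [11] is therefore nearly optimal among all summaries, for every $f$, once the weights are matched to the tolerance.

For $L_p^p$ with $p>2$, suppose the permitted error is $\varepsilon$ times the total distance plus $\eta\le\varepsilon$ times the total $p$th-power mass. The optimal size is then
$$\tilde\Theta\Big(\min\big\{n,\ \varepsilon^{-2}\min\{n,\varepsilon^{1-p}/\eta\}^{1-2/p}\big\}\Big).$$

Finally, we characterize the distances $\sum_h g(v_{1h},v_{2h})$ that have $(1\pm\varepsilon)$-sketches of polylogarithmic size (Theorem 6.2). This settles the coordinate-wise case of the question of Guha and Indyk on sketchable distances (see [5, 7]), in the model where each instance is available when it is summarized.

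**Roadmap:** Section 2 defines the model and $\Lambda$. The lower bound is in Section 3. We treat samples in Section 4 and general tolerances in Section 5. Section 6 contains extensions and Section 7 discusses related work.

## 2 Preliminaries

There is a set $K$ of $n\ge2$ keys, and there are $r\ge2$ instances. We treat $r$ as a constant. Key $h$ has value $v_{ih}$ in instance $i$, from a finite set $V$, and $\boldsymbol v(h)=(v_{1h},\dots,v_{rh})$. A problem consists of a function $f:V^r\to\mathbb R$ and a tolerance $c:V^r\to\mathbb R_{\ge0}$. We write $T=\sum_{h\in K}c(\boldsymbol v(h))$ and assume:

- **(T1)** $c(\boldsymbol v)$ does not increase when one entry of $\boldsymbol v$ is overwritten by a copy of another.
- **(T2)** There is a value $0\in V$ with $c(0,\dots,0)=0$, and $f(\boldsymbol v)=0$ whenever $c(\boldsymbol v)=0$.

Let $M\ge 2$ be such that $|V|\le M$ and the nonzero values of $c$ lie in $[1/M,M]$. The notation $\tilde O$ hides factors polynomial in $\log(nM)$. We call $f$ *distance-like* if it vanishes on constant vectors.

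**Summaries.** A *scheme* of size $s$ maps each instance separately to $s$ bits. It may use shared random hash functions, which are available to the estimator and are not counted in the size. The estimator receives $H$ and the $r$ summaries. The scheme has *error $\alpha$* if, for all data and every $H$,
$$\Pr\big[\,|\hat F(H)-F(H)|\le\alpha T\,\big]\ge 2/3 .$$
The median of $O(\log(1/\delta))$ independent copies fails with probability at most $\delta$.

**Euclidean tables.** A *table* is a function $d(a,b)=\|\Phi(a)-\Phi(b)\|^2$, where $\Phi$ maps $V$ to a Euclidean space. Tables form a closed convex cone. We use two facts of Schoenberg [24]. For every table $d$ there are unit vectors $k_a$ with $\langle k_a,k_b\rangle=e^{-d(a,b)}$. On a finite set of reals, $|a-b|^p$ is a table when $0<p\le2$.

**The program.** For a scale $t>0$, the *load* of a vector is
$$\ell_t(\boldsymbol v)=c(\boldsymbol v)/t+1/n .$$
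Vectors $\boldsymbol v$ and $\boldsymbol z$ *conflict at scale $t$* if, with $\ell=\max\{\ell_t(\boldsymbol v),\ell_t(\boldsymbol z)\}$,
$$\ell\le2\qquad\text{and}\qquad |f(\boldsymbol v)-f(\boldsymbol z)|\ge t\sqrt\ell .$$
To see the motivation, note that about $1/\ell$ keys of load $\ell$ fit within total tolerance $t$. Errors of $t\sqrt\ell$ on each of them, with random signs, add up to about $t$. A summary should therefore tell conflicting vectors apart.

Let $\lambda(t)$ be the infimum of the $\lambda\ge0$ for which some table $d$ satisfies
$$d(v_i,v_k)\le\lambda\,\ell_t(\boldsymbol v)\qquad\text{for all }\boldsymbol v\in V^r,\ i,k\in[r],\tag{A}$$
$$\sum_{i=1}^r d(v_i,z_i)\ge1\qquad\text{whenever }\boldsymbol v,\boldsymbol z\text{ conflict at scale }t.\tag{B}$$
This is a semidefinite program on $|V|$ points. We define
$$\Lambda=\Lambda(f,c)=\sup_{t>0}\lambda(t).$$
The table $d(a,b)=\mathbf 1[a\ne b]$ shows that $\Lambda\le n$. Increasing $c$ relaxes (A) and only removes conflicts, so it cannot increase $\Lambda$. We write $\bar\Lambda=\Lambda+1$, and for each $t$ we fix a table $d_t$ that satisfies (A) and (B) with $\lambda=\bar\Lambda$.

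**Theorem 2.1.** *Let $f$ be distance-like. Every scheme with error $10^{-5}$ has size $\Omega(\Lambda)$. There is a scheme with error $1080$ and size $O(\bar\Lambda\log^6(nM))$.*

The two parts are Theorems 3.1 and 5.1. Section 6 removes the assumption that $f$ is distance-like.

## 3 Arbitrary summaries

**Theorem 3.1.** *For any $f$, a scheme with error $10^{-5}$ has size $\Omega(\Lambda)$.*

We extract a table from the scheme. Let $\mathrm{Hel}^2(P,Q)=\frac12\|\sqrt P-\sqrt Q\|^2\le1$ be the squared Hellinger distance. We use three standard facts (see [6]):

- The total variation distance is at most $\sqrt2\,\mathrm{Hel}$.
- $\mathrm{Hel}^2$ is subadditive over product distributions.
- If a fair coin chooses between $P$ and $Q$, the mutual information between the coin and a draw from the chosen distribution is at least $\mathrm{Hel}^2(P,Q)$ bits.

Put $\delta=10^{-5}$. At a constant factor in size, we may assume that the scheme fails with probability at most $\delta$. Let $s$ be its size and $R$ all of its randomness. Fix a scale $t$ that has a conflict, since otherwise $\lambda(t)=0$.

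**Averaged constraints.** Let $\nu$ be any distribution on triples $(\boldsymbol v,i,k)$, and let $\sigma$ be any distribution on conflicts $q=(\boldsymbol v,\boldsymbol z)$. We will find a table $d$ with entries at most $r$ such that
$$\mathsf E_\nu\frac{d(v_i,v_k)}{\ell_t(\boldsymbol v)}\le4r^2s,\qquad \mathsf E_\sigma\sum_j d(v_j,z_j)\ge\frac18 .\tag{1}$$
These tables form a compact convex set, and the constraints are linear. By the minimax theorem, a single table then satisfies (1) for all $\nu$ and $\sigma$ at once. Multiplying it by $8$ gives $\lambda(t)\le32r^2s$, which proves the theorem.

**The data.** Write $\ell_q$ for the larger load in a conflict $q$. Each key independently draws one of the following types.

- *Noise* $(\boldsymbol v,i,k,j)$, with probability $\nu(\boldsymbol v,i,k)/(4rn\,\ell_t(\boldsymbol v))$ for each $j\in[r]$. The key receives $\boldsymbol v$, except that its value in instance $j$ is $v_i$ or $v_k$ according to a fair *hidden* coin.
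- *Signal* $q=(\boldsymbol v,\boldsymbol z)$, with probability $\sigma(q)/(4n\ell_q)$. The key receives $\boldsymbol v$ or $\boldsymbol z$ according to a fair *signal* coin.
- *Zero*, with the remaining probability. The key receives $(0,\dots,0)$.

Loads are at least $1/n$, so noise and signal each have total probability at most $1/4$. By (T1) and $c\le t\ell_t$, each contributes at most $t/4$ to the expected tolerance. Hence $\mathsf E[T]\le t/2$.

**The table.** Let $W_h$ consist of $R$ together with the types and signal coins of all keys other than $h$. Let $P^a_{jh}$ be the distribution of the summary of instance $j$, given $W_h$, when $v_{jh}$ is set to $a$. Each hidden coin affects only one instance. Therefore, given $W_h$ and $\boldsymbol v(h)=\boldsymbol v$, the $r$ summaries have the product distribution $\prod_jP^{v_j}_{jh}$. Define
$$d_j(a,b)=\frac1n\sum_h\mathsf E_{W_h}\mathrm{Hel}^2(P^a_{jh},P^b_{jh}),\qquad d=\sum_jd_j .$$
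This is a table with entries at most $r$.

**Noise is barely visible.** Let $D$ consist of $R$ and all types and signal coins, and let $S_j$ be the summary of instance $j$. Given $D$, the values $v_{jh}$ of different keys are independent. Therefore
$$s\ge I\big(S_j;(v_{jh})_{h\in K}\mid D\big)\ge\sum_hI(S_j;v_{jh}\mid D)\ge\frac1{4r}\,\mathsf E_\nu\frac{d_j(v_i,v_k)}{\ell_t(\boldsymbol v)} .$$
The last step keeps only the noise types of instance $j$ and applies the third fact. Summing over $j$ gives the first part of (1).

**Signals can be decoded.** By Markov's inequality, $T\le t/\sqrt\delta$ except with probability $\sqrt\delta/2$. Also, except with probability $20\delta$, the estimate is within $\delta T$ on at least $19/20$ of all sets $H$. Call the intersection of these two events *good*.

From the summaries, compute any vector $x\in\mathbb R^K$ such that
$$\Big|\sum_{h\in H}x_h-\hat F(H)\Big|\le\sqrt\delta\,t$$
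for at least $19/20$ of the sets $H$, and take $x=0$ if there is none. On the good event the vector of true values $f(\boldsymbol v(h))$ qualifies. The errors $e_h=x_h-f(\boldsymbol v(h))$ then satisfy $|\sum_{h\in H}e_h|\le2\sqrt\delta\,t$ for at least $9/10$ of the sets.

Apply this to $H$ and its complement. A sum of the $e_h$ with uniformly random signs has absolute value at most $4\sqrt\delta\,t$ with probability at least $4/5$. Its fourth moment is at most $3\|e\|^4$. By the Paley–Zygmund inequality, its absolute value is at least $\|e\|/3$ with probability at least $(8/9)^2/3>1/5$. So on the good event
$$\|e\|\le12\sqrt\delta\,t .$$

For a signal key of type $q$, guess the coin by taking the vector of $q$ whose $f$ value is closer to $x_h$. A wrong guess implies $e_h^2\ge t^2\ell_q/4$. On the good event, the sum of $\ell_q$ over wrongly guessed keys is thus at most $576\delta$.

In all cases this sum is at most $Z$, the sum of $\ell_q$ over all signal keys. We have $\mathsf E Z=1/4$, and $\mathrm{Var}\,Z\le2\,\mathsf EZ$ because $\ell_q\le2$. So $\mathsf EZ^2\le1$. By Cauchy–Schwarz, the expected sum of $\ell_q$ over wrong guesses is at most
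$$576\delta+\big(\sqrt\delta/2+20\delta\big)^{1/2}<1/16 .$$

Let $w_{hq}$ be the probability of a wrong guess at $h$, given that its type is $q$. The same expectation equals $\frac1{4n}\sum_h\mathsf E_\sigma w_{hq}$. Hence
$$\frac1n\sum_h\mathsf E_\sigma w_{hq}\le\frac14 .\tag{2}$$
The guess depends only on $h$, $q$, $R$ and the summaries. So $1-2w_{hq}$ is at most the expected total variation distance between $\prod_jP^{v_j}_{jh}$ and $\prod_jP^{z_j}_{jh}$. By (2), the first two facts and Jensen's inequality,
$$\frac12\le\sqrt2\,\Big(\mathsf E_\sigma\sum_jd_j(v_j,z_j)\Big)^{1/2}.$$
Since $d\ge d_j$, this gives the second part of (1). ∎

## 4 Shared-seed sampling

Each key has an independent seed $u_h\sim U[0,1]$, shared by all instances. We first give an estimator that combines rough information on many keys with finer information on a few. We then show that a PPS sample supplies this information.

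**Readings.** Suppose that the estimator knows a positive bound $\bar T\ge T$. Let $J=\lceil\log_2n\rceil$ and $\kappa=J+1$. For the levels $j=0,\dots,J$ put
$$t_j=2^{-j}\bar T,\qquad p_j=\min\{1,\kappa2^{-j}\},\qquad K_j=\{h: u_h\le p_j\}.$$
A *reading* is a number $y_{hj}$, given for $h\in K_j$. It may depend on the data, on $K_0,\dots,K_j$, and on randomness that is independent of the seeds. It is *valid* if
$$\ell_{t_j}(\boldsymbol v(h))\le2\ \Longrightarrow\ |y_{hj}-f(\boldsymbol v(h))|\le2t_j\sqrt{\ell_{t_j}(\boldsymbol v(h))} .$$

**The estimator.** Let $I_{hj}=\mathbf 1[h\in K_j]/p_j$. For $h\in K_j$ and $j\ge1$, let $\Delta_{hj}$ be $y_{hj}-y_{h,j-1}$ clipped to $[-9t_j,9t_j]$. The estimate is
$$\hat F(H)=\sum_{h\in H}\Big(y_{h0}+\sum_{j=1}^JI_{hj}\Delta_{hj}\Big).\tag{3}$$
Clipping makes it unnecessary to know the load of a key, and hence the level at which its readings stop being reliable.

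**Lemma 4.1.** *If all readings are valid with probability at least $0.98$, then for each $H$ we have $|\hat F(H)-F(H)|\le270\,\bar T$ with probability at least $0.88$.*

*Proof.* Let $\gamma_h=\ell_{\bar T}(\boldsymbol v(h))$, so that $\sum_h\gamma_h\le2$ and $\ell_{t_j}(\boldsymbol v(h))\le2^j\gamma_h$. Let $j_h$ be the largest $j\le J$ with $2^j\gamma_h\le2$. Since $\gamma_h\ge1/n$, we have $2^{j_h}\gamma_h\ge1$, that is, $t_{j_h}\le\bar T\gamma_h$.

For $j\le j_h$, define $e_{hj}=y_{hj}-f(\boldsymbol v(h))$ if $h\in K_j$ and this difference has absolute value at most $2\bar T\sqrt{2^{-j}\gamma_h}$. Otherwise put $e_{hj}=0$. In both cases $|e_{hj}|<3t_j$.

When all readings are valid, $e_{hj}$ is the true error for every $h\in K_j$ and $j\le j_h$. No clipping then occurs at these levels. Summation by parts gives
$$\hat F(H)-F(H)=\underbrace{\sum_{h\in H}\sum_{j<j_h}(I_{hj}-I_{h,j+1})e_{hj}}_{X}+\underbrace{\sum_{h\in H}\Big(I_{hj_h}e_{hj_h}+\sum_{j>j_h}I_{hj}\Delta_{hj}\Big)}_{Y}.$$
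We bound $X$ and $Y$ without conditioning on validity. Since $\mathsf EI_{hj}=1$,
$$\mathsf E|Y|\le\sum_h12\,t_{j_h}\le24\bar T .$$

Now condition on $K_0,\dots,K_j$ and on all randomness other than the seeds. This fixes every $e_{hj}$. The variables $I_{h,j+1}$ remain independent, with means $I_{hj}$. So the terms of $X$ are uncorrelated and have mean zero. Moreover,
$$\mathsf E(I_{hj}-I_{h,j+1})^2=1/p_{j+1}-1/p_j\le2^j/\kappa .$$
Therefore
$$\mathsf EX^2\le\sum_{j<J}\sum_h\frac{2^j}\kappa\cdot4\bar T^22^{-j}\gamma_h\le8\bar T^2 .$$
Thus $\mathsf E(|X|+|Y|)\le27\bar T$, and Markov's inequality completes the proof. ∎

**PPS samples are optimal.** Let $\mu:V\to\mathbb R_{\ge0}$ be a weight function with $\mu(0)=0$, and let $m_i=\sum_h\mu(v_{ih})$. The shared-seed PPS sample with parameter $k$ stores $m_i$, and stores the pair $(h,v_{ih})$ when $\mu(v_{ih})>0$ and
$$u_h\le k\,\mu(v_{ih})/m_i .\tag{4}$$
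Its expected size is at most $k$.

**Theorem 4.2.** *Let $c(\boldsymbol v)=\max_i\mu(v_i)$, and let $f$ be any function satisfying (T2). Either $n=O(\bar\Lambda)$, so that all keys can be stored, or shared-seed PPS samples with $k=O(\bar\Lambda\log n)$ and the estimator (3) have error $270r$.*

By Theorem 3.1, no summary of any kind is smaller by more than logarithmic factors, up to the constant in the error.

*Proof.* We may assume that $n\ge4r\bar\Lambda$. Take $k=4r\kappa\bar\Lambda$ and $\bar T=\sum_im_i$, which lies in $[T,rT]$. If $\bar T=0$, the answer is $0$.

Call a value $a$ *light* at level $j$ if $\mu(a)<t_j/(4r\bar\Lambda)$. Applying (A) to $(a,0,\dots,0)$ shows that a light value has
$$d_{t_j}(a,0)\le\bar\Lambda\big(\mu(a)/t_j+1/n\big)<1/(2r).$$
Let $\boldsymbol z$ be $\boldsymbol v(h)$ with its light entries replaced by $0$, and let $y_{hj}=f(\boldsymbol z)$. The load of $\boldsymbol z$ is at most that of $\boldsymbol v(h)$. By (B) the two vectors do not conflict at scale $t_j$, so the reading is valid.

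The reading is also available. If $h\in K_j$ and $v_{ih}$ is not light, then
$$u_h\le\kappa t_j/\bar T\le k\,\mu(v_{ih})/m_i ,$$
so the entry is sampled. Lemma 4.1 now applies. ∎

A key that is sampled in no instance has all readings equal to $0$. The estimator therefore touches only sampled keys.

## 5 Sampled sketches

With a general tolerance, a key can have large values and a small load, as when its values nearly agree. Such keys should cancel between instances. We arrange this by sketching each set $K_j$ with random phases whose correlations come from the table $d_{t_j}$.

**Theorem 5.1.** *If $f$ is distance-like, there is a scheme with error $1080$ and size $O(\bar\Lambda\log^6(nM))$. It applies the same map to every instance.*

We first assume that a bound $\bar T\ge T$ is known, and construct valid readings.

**The sketch.** Fix a level $j$, and write $t=t_j$ and $d=d_t$. Choose unit vectors $k_a$ with
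$$\langle k_a,k_b\rangle=e^{-3r\,d(a,b)} .$$
The sketch of this level has $Q=O(\log(nM))$ independent rows, each with $B=O(\kappa^2\bar\Lambda)$ buckets.

In each row, every key $h$ independently receives a uniformly random bucket and a standard Gaussian vector $G_h$. Its phase for the value $a$ is $\theta_h(a)=2\langle G_h,k_a\rangle$. For each bucket, instance $i$ stores the sum of $\theta_h(v_{ih})$ over the keys $h\in K_j$ in that bucket. The sum is reduced modulo $2\pi$ and rounded to within $10^{-3}$, so it takes $O(1)$ bits.

**Candidates.** Consider $h\in K_j$, an instance $i\ge2$, and values $a,b$. Let $C_1$ and $C_i$ be the sums stored by instances $1$ and $i$ in the bucket of $h$. The *score* of $(h,i,a,b)$ is the average over rows of
$$\cos\big(C_1-C_i-\theta_h(a)+\theta_h(b)\big).$$
A vector $\boldsymbol z$ is a *candidate* for $h$ if the score of $(h,i,z_1,z_i)$ is at least $0.95$ for all $i\ge2$. The reading $y_{hj}$ is $f(\boldsymbol z)$ for a candidate $\boldsymbol z$ that minimizes $c(\boldsymbol z)$. It is $0$ if there is no candidate.

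**The scores.** Let $\boldsymbol v=\boldsymbol v(h)$. Given $K_j$, and ignoring rounding, the Gaussian characteristic function shows that each cosine has expectation
$$\exp\Big(-2\big\|(k_{v_1}-k_{v_i})-(k_a-k_b)\big\|^2\Big)\prod_{h'\in K_j\setminus\{h\}}\Big(1-\frac{\omega_{h'i}}B\Big),\tag{5}$$
where, by (A),
$$0\le\omega_{h'i}=1-\exp\big(-2\|k_{v_{1h'}}-k_{v_{ih'}}\|^2\big)\le12r\bar\Lambda\,\ell_t(\boldsymbol v(h')) .$$
The loads of all keys sum to at most $2^j+1$. So the expectation of $\sum_{h'\in K_j}\omega_{h'i}$ over the seeds is at most $24r\kappa\bar\Lambda$.

We choose $B$ so that, by Markov's inequality and a union bound, these sums are at most $B/100$ for all $i$ and $j$ with probability $0.99$. The product in (5) is then in $[0.99,1]$. We choose $Q$ so that, by Hoeffding's inequality and a union bound, all scores at all levels are within $0.02$ of (5) with probability $0.99$.

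When both events hold, $\boldsymbol v$ is a candidate. Also, for every candidate $\boldsymbol z$ the exponential in (5) is at least $0.93$, which gives
$$\big\|(k_{v_1}-k_{v_i})-(k_{z_1}-k_{z_i})\big\|\le0.2\qquad\text{for all }i .\tag{6}$$

**The readings are valid.** Let $\boldsymbol z$ be the chosen candidate, and suppose that $\ell=\ell_t(\boldsymbol v)\le2$. Since $\boldsymbol v$ is itself a candidate, $\ell_t(\boldsymbol z)\le\ell$.

• **Case:** $d(v_1,v_i)\ge1/r$ for some $i$. Then $\langle k_{v_1},k_{v_i}\rangle\le e^{-3}<0.05$. Take the inner product of the vector in (6) with $k_{v_1}$. All inner products among the $k_a$ are nonnegative, so we obtain $\langle k_{v_1},k_{z_1}\rangle\ge0.75$. Hence $\|k_{v_1}-k_{z_1}\|\le0.71$.

By (6), $\|k_{v_{i'}}-k_{z_{i'}}\|\le0.91$ for every $i'$. So $\langle k_{v_{i'}},k_{z_{i'}}\rangle>1/2$, and thus $d(v_{i'},z_{i'})<1/r$. By (B), $\boldsymbol v$ and $\boldsymbol z$ do not conflict, which means that $|f(\boldsymbol v)-f(\boldsymbol z)|<t\sqrt\ell$.

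• **Case:** $d(z_1,z_i)\ge1/r$ for some $i$. The same argument applies with $\boldsymbol v$ and $\boldsymbol z$ exchanged.

• **Case:** neither holds. By (B), $\boldsymbol v$ does not conflict with $(v_1,\dots,v_1)$. This constant vector has $f=0$, and by (T1) its load is at most $\ell$. So $|f(\boldsymbol v)|<t\sqrt\ell$. Likewise $|f(\boldsymbol z)|<t\sqrt\ell$, and the two values differ by less than $2t\sqrt\ell$.

Thus all readings are valid with probability $0.98$, and Lemma 4.1 applies. For one value of $\bar T$, the size is $O(\kappa QB)=O(\bar\Lambda\log^4(nM))$.

**Unknown total tolerance.** We have $T=0$ or $1/M\le T\le nM$. Run the construction for each of the $O(\log(nM))$ values $\bar T=2^b/M$, with $b=0,1,\dots$, up to the first that reaches $nM$. For each one, take the median of $O(\log(nM))$ copies, and form the interval of radius $270\bar T$ around it. To $\bar T=0$ assign the interval $\{0\}$.

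With probability at least $2/3$, all intervals with $\bar T\ge T$ contain $F(H)$. Find the smallest $\bar T$ such that the intervals from $\bar T$ upward have a common point, and output such a point. Let $T^*\le2T$ be the smallest value in the list that is at least $T$. The output and $F(H)$ both lie in the interval of $T^*$, so they differ by at most $540T^*\le1080T$. This proves Theorem 5.1. ∎

The construction needs $d_t$ for only $O(\log(nM))$ scales. Decoding takes time polynomial in $n$, $|V|^r$ and $\log M$.

**The exponentiated range.** For $L_p^p$ distances the program can be solved up to constants.

**Corollary 5.2.** *Fix $p>0$. Let $V=\{0,\dots,U\}$ with $U\ge n$, let $f=\mathrm{RG}_p$, and let*
$$c(\boldsymbol v)=\varepsilon\,\mathrm{RG}_p(\boldsymbol v)+\eta\,(\max\boldsymbol v)^p,\qquad0\le\eta\le\varepsilon\le1/4 .$$
*With $N=\min\{n,\varepsilon^{1-p}/\eta\}$, where $N=n$ if $\eta=0$,*
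$$\Lambda=\begin{cases}\Theta\big(\min\{n,\ \varepsilon^{-2}\}\big)&p\le2,\\[2pt] \Theta\big(\min\{n,\ \varepsilon^{-2}N^{1-2/p}\}\big)&p>2.\end{cases}$$

The calculation is in Appendix A. Scaling $\varepsilon$ and $\eta$ by a constant changes this expression by a constant factor. For $\varepsilon$ below an absolute constant, it is therefore the optimal size up to polylogarithmic factors.

At $\eta=0$ and $p>2$ we obtain $\min\{n,\varepsilon^{-2}n^{1-2/p}\}$, the familiar size of linear sketches. At $\eta=\varepsilon$ we obtain $\min\{n,\varepsilon^{-\max\{2,p\}}\}$. There the tolerance is within a factor $2$ of $\varepsilon(\max\boldsymbol v)^p$, so by Theorem 4.2 it is met by sampling in proportion to $p$th powers.

## 6 Extensions

**Functions that are not distance-like.** For a general $f$, let $f_0(a)=f(a,\dots,a)$ and $c_0(a)=c(a,\dots,a)$. Define two distance-like problems, the second on two instances:
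$$f'(\boldsymbol v)=f(\boldsymbol v)-f_0(v_1),\qquad c'=c,$$
$$f''(a,b)=f_0(a)-f_0(b),\qquad c''(a,b)=\max\{c_0(a),c_0(b)\}.$$
Both satisfy (T1) and (T2).

Given a scheme for $f$, let each instance store the summaries it would produce in all $r$ roles. These estimate the sum of $f_0$ over $H$ for that instance, with tolerance $c_0$. Since $c_0(v_1)\le c(\boldsymbol v)$, we obtain schemes for $f'$ and $f''$.

Conversely, $f(\boldsymbol v)=f'(\boldsymbol v)+f''(v_1,0)$ and $c''(v_1,0)\le c(\boldsymbol v)$. The estimator can compute the summary of the all-zero instance itself, so schemes for $f'$ and $f''$ give one for $f$.

Both reductions change size and error by constant factors. Theorem 2.1 therefore holds for every $f$, with other constants and with $\Lambda(f',c')+\Lambda(f'',c'')$ in place of $\Lambda$.

**Independent samples.** Suppose that the instances use independent seeds $u_{ih}$, which are known to the estimator. Let instance $i$ sample $h$ when $u_{ih}^r\le k\mu(v_{ih})/m_i$. The variable $u_h=\max_iu_{ih}^r$ is uniform, and every entry that satisfies (4) for this $u_h$ is sampled. So the guarantee of Theorem 4.2 holds for independent samples. By Jensen's inequality their expected size is at most $n^{1-1/r}k^{1/r}$. We do not claim that this size is optimal for each $f$.

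**Queries without selection.** For relative error, the lower bound survives with only the query $H=K$.

**Lemma 6.1.** *Let $f\ge0$ and $c=\varepsilon f$, with $\varepsilon\le1$. A scheme that has error $10^{-5}$ on the single query $H=K$ has size $\Omega(\varepsilon^2\Lambda)$.*

*Proof.* For a conflict $(\boldsymbol v,\boldsymbol z)$ with larger load $\ell$, let $\Delta=|f(\boldsymbol v)-f(\boldsymbol z)|$ and $G=\max\{f(\boldsymbol v),f(\boldsymbol z)\}$. From $t\sqrt\ell\le\Delta\le G\le t\ell/\varepsilon$ and $\ell\le2$ we obtain
$$\Delta\ge\varepsilon t,\qquad\varepsilon G\le\sqrt2\,\Delta .\tag{7}$$

In the proof of Theorem 3.1, remove the signal types and multiply the noise probabilities by $\delta\varepsilon^2$. The first bound in (1) becomes $4r^2s/(\delta\varepsilon^2)$. The expected sum of $f$ over the noise keys is at most $\delta\varepsilon t/4$. By (7), this sum is at most $\Delta/8$ except with probability $2\delta$.

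Now plant $\boldsymbol v$ or $\boldsymbol z$ at any key $h$. Except with probability $3\delta$, the estimate differs from the planted $f$ value by at most $\Delta/8+\delta\varepsilon(G+\Delta/8)<\Delta/2$. So the planted vector can be guessed with error probability at most $3\delta$. This gives (2), and the rest of the proof is unchanged. ∎

Thus, up to the constant in the error, any sketch of a coordinate-wise distance can be replaced by one that also supports selections, at a factor $\tilde O(\varepsilon^{-2})$ in size.

**Which distances can be sketched.** Let $r=2$. Consider a family of functions $g=g_M$, each on at most $M$ values, with $g(a,a)=0$ and $g(a,b)\in[1/M,M]$ for $a\ne b$. Call the family *sketchable* if, for all $n$ and $\varepsilon$, summaries of size $\mathrm{poly}(1/\varepsilon,\log(nM))$ estimate $\sum_{h\in K}g(v_{1h},v_{2h})$ within a factor $1\pm\varepsilon$.

Let $D(g)$ be the least $D$ such that $g\le\Psi\le Dg$ for some table $\Psi$. Let $R_\varepsilon(g)$ be the least $R\ge0$ such that, for all $a,b,a',b'$,
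$$|g(a,b)-g(a',b')|\le\varepsilon\max\{g(a,b),g(a',b')\}+R\,\big(g(a,a')+g(b,b')\big).$$

**Theorem 6.2.** *The family is sketchable if and only if $D(g)\le\mathrm{polylog}(M)$ and $R_\varepsilon(g)\le\mathrm{poly}(1/\varepsilon,\log M)$.*

*Proof.* Let $\Lambda=\Lambda(g,\varepsilon g)$, with $\varepsilon\le1/4$. By Theorem 5.1 and Lemma 6.1, it suffices to show that
$$\Lambda\le2D(g)R_{\varepsilon/3}(g)/\varepsilon^2$$
for all $n$, and that for $n\ge2M^2$,
$$R_{2\varepsilon}(g)\le2\bar\Lambda,\qquad D(g)=O(\bar\Lambda\log M).$$

For the first bound, let $R=R_{\varepsilon/3}(g)$. By (7), every conflict between $(a,b)$ and $(a',b')$ has $R\,(g(a,a')+g(b,b'))\ge\Delta/2\ge\varepsilon t/2$. So the table $2R\Psi/(\varepsilon t)$ satisfies (B). It satisfies (A) with $\lambda=2D(g)R/\varepsilon^2$.

Now let $n\ge2M^2$ and $0<G\le2M$. By (A),
$$d_{\varepsilon G}(a,b)\le2\bar\Lambda\,g(a,b)/G .\tag{8}$$
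Suppose that $|g(a,b)-g(a',b')|>2\varepsilon G$, where $G$ is the larger of the two values. Then the two pairs conflict at scale $\varepsilon G$. By (B) and (8),
$$|g(a,b)-g(a',b')|\le G\le2\bar\Lambda\,\big(g(a,a')+g(b,b')\big).$$
This bounds $R_{2\varepsilon}$.

Finally, let $G$ range over the powers of two in $[1/M,2M)$, and put
$$\Psi=\sum_G2G\,\big(1-e^{-d_{\varepsilon G}}\big).$$
This is a table, by Schoenberg's first fact. By (8), $\Psi\le O(\bar\Lambda\log M)\,g$. If $g(a,b)\in(G/2,G]$, then $(a,b)$ conflicts with $(a,a)$ at scale $\varepsilon G$. So $d_{\varepsilon G}(a,b)\ge1$, and $\Psi(a,b)\ge G\ge g(a,b)$. ∎

The second condition does not follow from the first. The Kullback–Leibler divergence $g(a,b)=a\ln(a/b)-a+b$ on $\{1,\dots,U\}$ is within a factor $O(\log U)$ of the table $(\sqrt a-\sqrt b)^2$. But comparing $(U,1)$ with $(U,2)$ gives $R_\varepsilon=\Omega(U)$ at $\varepsilon=1/(2\ln U)$.

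## 7 Related work

Cohen [11, 12] and Cohen and Kaplan [13] fix a sampling scheme and seek the best unbiased nonnegative estimator for it. We let the summary vary as well, and allow a bias within the permitted error. Coordinated samples were shown to compete with linear sketches for inner products by Daliri et al. [14], and min-wise hashing to be optimal for intersections of two sets by Pagh, Stöckel and Woodruff [21]. Andoni, Błasiok and Filtser [2] proved a nearly tight one-way bound of $\varepsilon^{-\max\{2,p\}}$ for inner products between $\ell_p$ and its dual. We know of no earlier theorem that makes sampling optimal for all multi-instance functions.

The closest general results concern sums $\sum_h g(|x_h|)$ over a stream, which cover distances that depend only on coordinate differences. Braverman and Ostrovsky [8] classified the monotone $g$. Braverman, Chestnut, Woodruff and Yang [7] classified nearly all $g$, and our condition on $R_\varepsilon$ is an analogue of their predictability. Pettie and Wang [22] sketch every characteristic exponent of a Lévy process. Those results handle unaggregated streams, which ours do not. Other divergences are hard in streams [16], although several can be sketched once the data is aggregated [1]. For norms, Andoni, Krauthgamer and Razenshteyn [5] showed that constant-factor sketching is equivalent to embedding. Khot and Naor [18] showed that their characterization fails for general metrics.

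The case $\eta=0$ of Corollary 5.2 agrees with known bounds for $L_p$ sketches [4, 6, 17, 20]. To our knowledge, the tradeoff in $\eta$ is new.

Our proofs build on several known ideas. The conditional information argument is due to Bar-Yossef, Jayram, Kumar and Sivakumar [6]. Andoni, Jayram and Pătraşcu [3] used it to turn protocols for product metrics into Euclidean embeddings. Decoding from random subset sums follows Dinur and Nissim [15]. Combining the two, with signals weighted by load, is what gives the tight dependence on accuracy. The estimator (3) is a clipped telescoping sum, related to the J estimator [13], recursive sketches [9, 17] and the estimators of Rhee and Glynn [23]. The buckets are those of CountSketch [10], read through characteristic functions as in [22]. The choice of $\bar T$ is Lepski's rule [19].

## 8 Conclusion

The space needed for a sum aggregate is determined, up to polylogarithmic factors, by a Euclidean embedding problem on the values of one key. Sum estimators over shared seeds always attain this bound. When error is measured against mass, a plain weighted sample attains it.

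We have not optimized the constants or the logarithmic factors, and we have not evaluated the constructions on data. The exact dependence on the number of instances, and the optimal size for each $f$ without shared randomness, remain open.

## References

[1] A. Abdullah, R. Kumar, A. McGregor, S. Vassilvitskii, and S. Venkatasubramanian. Sketching, embedding, and dimensionality reduction for information spaces. arXiv:1503.05225.

[2] A. Andoni, J. Błasiok, and A. Filtser. Communication complexity of inner product in symmetric normed spaces. arXiv:2211.13473.

[3] A. Andoni, T. S. Jayram, and M. Pătraşcu. Lower bounds for edit distance and product metrics via Poincaré-type inequalities. SODA, 2010.

[4] A. Andoni, R. Krauthgamer, and K. Onak. Streaming algorithms via precision sampling. FOCS, 2011.

[5] A. Andoni, R. Krauthgamer, and I. Razenshteyn. Sketching and embedding are equivalent for norms. SIAM J. Comput., 47(3), 2018.

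[6] Z. Bar-Yossef, T. S. Jayram, R. Kumar, and D. Sivakumar. An information statistics approach to data stream and communication complexity. J. Comput. System Sci., 68(4), 2004.

[7] V. Braverman, S. R. Chestnut, D. P. Woodruff, and L. F. Yang. Streaming space complexity of nearly all functions of one variable on frequency vectors. PODS, 2016.

[8] V. Braverman and R. Ostrovsky. Zero-one frequency laws. STOC, 2010.

[9] V. Braverman and R. Ostrovsky. Generalizing the layering method of Indyk and Woodruff: Recursive sketches for frequency-based vectors on streams. APPROX-RANDOM, 2013.

[10] M. Charikar, K. Chen, and M. Farach-Colton. Finding frequent items in data streams. ICALP, 2002.

[11] E. Cohen. Distance queries from sampled data: Accurate and efficient. KDD, 2014. arXiv:1203.4903.

[12] E. Cohen. Estimation for monotone sampling: Competitiveness and customization. PODC, 2014.

[13] E. Cohen and H. Kaplan. What you can do with coordinated samples. RANDOM, 2013.

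[14] M. Daliri, J. Freire, C. Musco, A. Santos, and H. Zhang. Sampling methods for inner product sketching. arXiv:2309.16157.

[15] I. Dinur and K. Nissim. Revealing information while preserving privacy. PODS, 2003.

[16] S. Guha, P. Indyk, and A. McGregor. Sketching information divergences. COLT, 2007.

[17] P. Indyk and D. P. Woodruff. Optimal approximations of the frequency moments of data streams. STOC, 2005.

[18] S. Khot and A. Naor. The Andoni–Krauthgamer–Razenshteyn characterization of sketchable norms fails for sketchable metrics. arXiv:1810.04321.

[19] O. V. Lepski. On a problem of adaptive estimation in Gaussian white noise. Theory Probab. Appl., 35(3), 1991.

[20] Y. Li and D. P. Woodruff. A tight lower bound for high frequency moment estimation with small error. RANDOM, 2013.

[21] R. Pagh, M. Stöckel, and D. P. Woodruff. Is min-wise hashing optimal for summarizing set intersection? PODS, 2014.

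[22] S. Pettie and D. Wang. A unified construction of streaming sketches via the Lévy–Khintchine representation theorem. arXiv:2410.17426.

[23] C.-H. Rhee and P. W. Glynn. Unbiased estimation with square root convergence for SDE models. Operations Research, 63(5), 2015.

[24] I. J. Schoenberg. Metric spaces and positive definite functions. Trans. Amer. Math. Soc., 44, 1938.

## Appendix A. Derivation of $\Lambda$ for $\mathrm{RG}_p$

We prove Corollary 5.2. Recall that $\Lambda\le n$. For a conflict $(\boldsymbol v,\boldsymbol z)$ with larger load $\ell$, let $m=\max_i|v_i-z_i|$. The ranges of $\boldsymbol v$ and $\boldsymbol z$ differ by at most $2m$, and both $f$ values are at most $t\ell/\varepsilon$. In the lower bounds, $(a,b)$ stands for the vector $(a,b,\dots,b)$.

**Upper bound for $p\le2$.** In a conflict,
$$2m^{p/2}\ge\big|\sqrt{f(\boldsymbol v)}-\sqrt{f(\boldsymbol z)}\big|\ge\frac{t\sqrt\ell}{2\sqrt{t\ell/\varepsilon}}=\frac{\sqrt{\varepsilon t}}2 .$$
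So the table $16|a-b|^p/(\varepsilon t)$ satisfies (B). It satisfies (A) with $\lambda=16/\varepsilon^2$.

**Lower bound for all $p$.** Let $t=\min\{1/(4\varepsilon),\sqrt n/2\}$. The load of $(1,0)$ is $\ell\le2\varepsilon/t+1/n$. Hence $\ell\le2$, $t^2\ell\le3/4$ and $\ell=O(\varepsilon^2+1/n)$. So $(1,0)$ conflicts with $(0,0)$, which forces $d(1,0)\ge1$. By (A),
$$\lambda(t)\ge1/\ell=\Omega(\min\{n,\varepsilon^{-2}\}).$$

**Upper bound for $p>2$.** Write $t=\varepsilon W^p$. In a conflict both ranges are at most $W\ell^{1/p}$, so
$$\varepsilon W^p\sqrt\ell\le|f(\boldsymbol v)-f(\boldsymbol z)|\le2mp\,(W\ell^{1/p})^{p-1}.$$
Since $\ell\le2$, this gives $m\ge2\rho$, where $\rho=\varepsilon W/(8p)$. The table of the map $\Phi(a)=\max\{a-\rho,0\}/\rho$ therefore satisfies (B).

Constraint (A) is trivial when $\max\boldsymbol v\le\rho$. Otherwise, let $x=(\max\boldsymbol v-\min\boldsymbol v)/W$. Then
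$$\ell_t(\boldsymbol v)\ge x^p+\frac{\eta\,\varepsilon^{p-1}}{(8p)^p}+\frac1n=\Omega(x^p+1/N),$$
while
$$d(v_i,v_k)\le(8p/\varepsilon)^2x^2\le(8p/\varepsilon)^2N^{1-2/p}\,(x^p+1/N).$$
So $\lambda(t)=O(\varepsilon^{-2}N^{1-2/p})$.

**Lower bound for $p>2$.** First suppose that $n\ge\varepsilon^{-p}$. Since $\eta\le\varepsilon$, we then have $N\ge\varepsilon^{-p}$. Let
$$W=\lceil N^{1/p}\rceil,\qquad k=\lceil3\varepsilon W\rceil\le4\varepsilon W\le W,\qquad t=2\varepsilon W^p .$$
The vectors $(0,W)$ and $(k,W)$ have load at most $2$. Their $f$ values differ by at least $kW^{p-1}\ge3\varepsilon W^p>\sqrt2\,t$. So they conflict, and $d(0,k)\ge1$.

For $0\le a<k$, the load of $(a,a+1)$ is at most
$$\frac{\varepsilon+\eta k^p}{t}+\frac1n=O(1/N).$$
The triangle inequality for $\sqrt d$ along $0,1,\dots,k$ gives $1\le k^2\cdot O(\lambda/N)$. Hence $\Lambda=\Omega(\varepsilon^{-2}N^{1-2/p})$.

If $n<\varepsilon^{-p}$, then $N=n$ and the claim is that $\Lambda=\Omega(n)$. For $n<4^p$ this follows from the lower bound for all $p$. Otherwise, raise $\varepsilon$ to $n^{-1/p}\le1/4$, which cannot increase $\Lambda$, and apply the case just proved. ∎
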